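\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Qq}{{\mathcal Q}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\rk}{{\rm rk}}

\begin{document}

\title[Holomorphic forms on moduli of sheaves]{Holomorphic forms on moduli spaces of sheaves on a surface}
\author{Claude}
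\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14D20; Secondary 14J60, 14J29, 14C15}

\keywords{Vector bundle, Surface, Moduli space, Hodge number, Zero-cycle, Elementary transformation}

\begin{abstract}
Let $M$ be the moduli space of semistable sheaves of rank $r\geq 2$ and fixed determinant on an arbitrary smooth complex projective surface $X$. We show that there is a constant $N$, independent of $c_2$, such that in all degrees $p\leq \dim M-N$ the algebra $\bigoplus H^{p,0}(M)$ is freely generated by the one-forms and two-forms coming from $X$. This determines all but boundedly many of the Hodge numbers $h^{p,0}(M)$. The proof shows that the $N$-th power of the determinant class is supported on a subvariety whose points behave, for rational equivalence, as they would if $X$ were a K3 surface.
\end{abstract}

\maketitle

\section{Introduction}

Semistable sheaves with given rank, determinant and $c_2$ on a projective surface $X$ are parametrized by a projective scheme $M$ \cite{Gieseker} \cite{Maruyama}. When $c_2$ is large, $M$ is irreducible and generically smooth of the expected dimension \cite{Donaldson} \cite{GiesekerLi} \cite{OGradyBasic}. On a K3 surface one also knows its Hodge numbers and its zero-cycles. On a surface of general type these have remained almost entirely unknown. Mestrano and Simpson \cite{MS} chose the quintic surface as a test case because it is close to a K3 surface, and found the exact value of $c_2$ from which the moduli space of rank two bundles of odd degree is good. It is natural to ask how much of the global K3 picture survives in the good range.

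This paper answers that question for holomorphic forms, on every surface and in every rank, apart from a bounded number of degrees.

The second Chern class of a family of sheaves is a correspondence, so a holomorphic form $\omega$ on $X$ induces a form $\tau (\omega )$ of the same degree on $M$. In degree two this is the form of Mukai \cite{Mukai} and Tyurin \cite{Tyurin}, see \cite[\S 2]{OGradySurvey}. We get a homomorphism of graded algebras
$$
\tau : \Aa := {\textstyle \bigwedge ^{\bullet}} H^0(\Omega ^1_X)\otimes {\rm Sym}^{\bullet}H^0(K_X)
\longrightarrow \bigoplus _p H^{p,0}(M),
$$
where $H^0(K_X)$ is placed in degree two. Here $H^{p,0}(M)$ is the $(p,0)$ part of the mixed Hodge structure on $H^p(M)$. If $M$ is smooth, or has rational singularities, it is the space of all holomorphic $p$-forms on a resolution.

Our main result, Theorem \ref{main}, says that {\em there is a constant $N$ independent of $c_2$ such that}
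$$
\tau :\Aa ^p \stackrel{\cong}{\longrightarrow} H^{p,0}(M)\qquad \mbox{\em for all }\; p\leq \dim M-N .
$$
In this range $h^{p,0}(M)$ is therefore the coefficient of $t^p$ in $(1+t)^{q}/(1-t^2)^{p_g}$, as it is for a large Hilbert scheme of points on $X$. No hypothesis is made on $K_X$ or on the polarization, and strictly semistable sheaves are allowed.

Behind this lies a statement about zero-cycles. On a K3 surface, Marian and Zhao \cite{MarianZhao} proved the conjecture of Shen, Yin and Zhao that the class of a point $[F]$ in $\CH _0(M)$ is determined by $c_2(F)\in \CH _0(X)$. Theorem \ref{cycles} says that on any surface the same is true, with rational coefficients, for the points of a closed subset $V\subset M$ which supports the $N$-th power of the determinant class.

The Hodge numbers of $M$ are known in many cases when $X$ is not of general type, usually through a comparison with Hilbert schemes; see for example \cite{GoettscheHuybrechts} \cite{Yoshioka} \cite{Bridgeland}. For an arbitrary surface, the closest earlier result we know is Li's calculation of $H^1$ and $H^2$ in rank two \cite{LiBetti}. Coskun and Woolf \cite{CoskunWoolf} conjecture that the cohomology in each fixed degree stabilizes as $c_2\rightarrow \infty$ to that of the rank one case. Our theorem gives this for classes of type $(p,0)$. Its range is far larger than a stable range, since the number of degrees left out does not grow with $c_2$.

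The usual way to find generators for the cohomology of $M$ is to write the diagonal as a Chern class of a complex of $\Ext$ groups \cite{EllingsrudStromme} \cite{BeauvilleDiag} \cite{Markman}. On a surface of general type this fails because of the groups $\Ext ^2(F,F')=\Hom (F',F\otimes K_X)^{\ast}$, the analogues for two sheaves of the obstruction spaces studied in \cite{MS}. We get around it in two steps.

One step, in \S \ref{sec-fat}, concerns a subvariety $W\subset M$ of bounded codimension whose sheaves have a singularity of large but fixed length at a fixed point. After an elementary transformation the groups $\Ext ^2$ vanish, and the Chern class method applies to the points of $W$. So every form on $M$ agrees along $W$ with an element of $\tau (\Aa )$.

The other step, in \S \ref{sec-curves} and \S \ref{sec-lefschetz}, is a Lefschetz theorem saying that a form of degree at most $\dim M-N$ is determined by its restriction to $W$. We restrict sheaves to a fixed {\em non-reduced} curve $C\subset X$. Where the restrictions are indecomposable and bounded, the determinant line bundle can be trivialized. If the restriction is decomposable or very unstable, the sheaf is joined to $W$ by rational curves. The use of the determinant line bundle and of elementary transformations to reach the boundary comes from O'Grady \cite{OGradyBasic}, and restriction to curves is also the basis of Li's Lefschetz argument \cite{LiBetti}. The new point is that the non-reduced curve produces rational curves, and so a loss $N$ which is independent of $c_2$.

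Several questions remain open. Our constant $N$ is large, so the theorem says nothing about the small values of $c_2$ treated in \cite{MS}. Some restriction near the top degree is to be expected. There are Calabi--Yau moduli spaces on Enriques surfaces \cite{Sacca}, and the formula proposed by G\"ottsche and Kool \cite{GoettscheKool} suggests many additional forms when $X$ is of general type. Can one take $N=1$ for a quintic and $c_2\gg 0$? We do not examine whether the singularities of $M$ are rational (see \cite{Yamada} for this problem), and we do not treat $H^{p,p'}$ when both indices are positive.

\section{Forms and rational curves on the moduli space}

Let $X$ be a smooth connected projective surface over $\cc$, with a polarization $H$ which we may assume very ample. Fix $r\geq 2$ and a line bundle $L$. Let $M=M(n)$ be the moduli space, with its reduced structure, of Gieseker semistable torsion-free sheaves of rank $r$, determinant $L$ and $c_2=n$. A {\em constant} may depend on $(X,H,r,L)$ but not on $n$. Projections along $X$ are denoted by $\pi$.

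A torsion-free sheaf $F$ is {\em $e$-stable} if $\mu (A)<\mu (F)-e$ for every subsheaf $A$ with $0<\rk (A)<\rk (F)$. This is an open condition which depends only on $F^{\ast\ast}$. For $e=0$ it is $\mu$-stability.

\subsection{Known facts}
We use the following results.

\smallskip
\noindent
(A)---For $n\gg 0$, $M(n)$ is nonempty and irreducible of dimension
$$
\chi (\Oo _X)-\chi (F,F)=2rn-(r-1)L^2-(r^2-1)\chi (\Oo _X),
$$
and its general point is a $\mu$-stable vector bundle \cite[Corollary B$'$, Theorem D]{OGradyBasic}.

\smallskip
\noindent
(B)---For fixed $e$, the codimension of the complement of the $e$-stable locus in $M(n)$ tends to infinity with $n$ \cite[\S 5]{OGradyBasic} \cite[\S 9.1]{HL}.

\smallskip
\noindent
(C)---Let $C$ be an effective divisor linearly equivalent to a positive multiple of $H$. The polynomial $\chi _C(t):=\chi (F|_C(tH))$ is independent of $n$. There is a line bundle $\Ll _C$ on $M$ whose pullback to any family is the determinant bundle with fibers
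\begin{equation}
\label{det}
\det R\Gamma (F|_C(H))^{\otimes \chi _C(0)}\otimes \det R\Gamma (F|_C)^{\otimes -\chi _C(1)}.
\end{equation}
It is numerically a positive multiple of the line bundle of Le Potier and Li. A power of the latter is globally generated and embeds the locus of $\mu$-stable vector bundles \cite{LiDet} \cite[\S\S 8.1, 8.2]{HL}.

\smallskip
\noindent
(D)---For $k\gg 0$ there is a fine projective moduli space of pairs $(F,s)$, where $F$ is semistable and $s\in H^0(F(kH))$ is not a section of any proper subsheaf with the same reduced Hilbert polynomial \cite{LePotier} \cite{Lin}. It surjects onto $M$, and over the stable locus it is a bundle of projective spaces $\pp H^0(F(kH))$.

\subsection{Holomorphic forms}
For a projective variety $Y$, let $H^{p,0}(Y)$ be the $(p,0)$ part of ${\rm Gr}^W_pH^p(Y,\cc )$. Choose surjections $Y_0\rightarrow Y$ and $Y_1\rightarrow Y_0\times _YY_0$ with $Y_0$, $Y_1$ smooth and projective. By \cite[8.2.5]{Deligne}, $H^{p,0}(Y)$ is the space of holomorphic $p$-forms on $Y_0$ whose two pullbacks to $Y_1$ agree. We call its elements {\em forms on $Y$}. They pull back to holomorphic forms on any smooth variety mapping to $Y$, by means of a compactification. A form which vanishes on a closed subset also vanishes on every subvariety of it.

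For a family $\Ff$ of sheaves over a smooth projective variety $S$, and $\omega \in H^0(\Omega ^i_X)$ with $i=1,2$, put
$$
\tau _{\Ff}(\omega ):=\pi _{\ast}(c_2(\Ff )\cup \omega )\in H^{i,0}(S).
$$
By Mumford's theorem \cite{Mumford} \cite[Chapter 10]{Voisin}, this depends only on the classes $c_2(\Ff _s)\in \CH _0(X)$ for general $s\in S$. Semistable sheaves defining the same point of $M$ have the same such class. So the form obtained from the family in (D) descends to $\tau (\omega )\in H^{i,0}(M)$, and the pullback of $\tau (\omega )$ to any family $\Ff$ is $\tau _{\Ff}(\omega )$. This defines the homomorphism $\tau$ on $\Aa$.

\subsection{Chains of rational curves}
Write $F\sim F'$ if the corresponding points of $M$ are joined by a chain of rational curves. For a subset $W\subset M$, let $W^{\sim}$ be the set of points which are $\sim$ to a point of $W$.

\begin{lemma}
\label{chains}
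Let $W\subset M$ be closed, and let $Y\subset M$ be an irreducible closed subvariety with a dense open subset contained in $W^{\sim}$. Then $Y\subset W^{\sim}$, and any form on $M$ vanishing on $W$ vanishes on $Y$.
\end{lemma}
\begin{proof}
Consider chains of maps $u_1,\ldots ,u_k:\pp ^1\rightarrow M$ with $u_1(0)\in Y$, $u_i(\infty )=u_{i+1}(0)$ and $u_k(\infty )\in W$. They are parametrized by countably many smooth varieties, so one of these, $S$, dominates $Y$. A specialization of a connected union of rational curves is again one, which gives $Y\subset W^{\sim}$. Any holomorphic form on $S\times \pp ^1$ comes from $S$, so it has the same restriction at $0$ and at $\infty$. Applying this to each $u_i$ gives the second assertion.
\end{proof}

\begin{lemma}
\label{punctual}
Suppose $F,F'\in M$ are $\mu$-stable with the same double dual $E$, and that $E/F$ and $E/F'$ have the same length at each point. Then $F\sim F'$.
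\end{lemma}
\begin{proof}
The scheme of quotients of $E$ of given length supported at a given point is irreducible \cite{EllingsrudLehn}. The curvilinear quotients form an open subset which is homogeneous under a connected linear algebraic group. So this projective scheme is unirational, hence rationally chain connected. All the kernels are $\mu$-stable.
\end{proof}

\section{Rational curves from elementary transformations}
\label{sec-curves}

In this section and the next we fix an integer $m\geq 1$. Choose a smooth curve $D\in |aH|$, of genus $g$, with $a$ so large that
\begin{equation}
\label{Dlarge}
D^2+1-g=\tfrac{1}{2}(D^2-K_X.D)>m.
\end{equation}
Put $e:=D.H$. For a point $x\in D$, let $\partial _x\subset M$ be the set of $\mu$-stable sheaves $F$ such that $F^{\ast\ast}/F$ has length at least $m$ at $x$. We look for conditions ensuring that a sheaf lies in $\partial _x^{\sim}$.

Let $E$ be a vector bundle and $E|_D\rightarrow Q$ a quotient bundle of rank $k$, with $0<k<r$. The elementary transformation $E':=\ker (E\rightarrow Q)$ is a vector bundle. The image of $E(-D)$ in $E'|_D$ is a subbundle
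$$
\iota :S:=Q(-D)\hookrightarrow E'|_D,
$$
and $E$ is the preimage of $S(D)$ in $E'(D)$. Following \cite[\S 1]{OGradyBasic}, we deform $E$ by moving $S$. The next lemma is an explicit instance of bend and break.

\begin{lemma}
\label{break}
Let $F\in M$ be $e$-stable, let $E=F^{\ast\ast}$, and let $Q$ be as above. Suppose $\psi :S\rightarrow E'|_D$ vanishes to order at least $m$ at $x$ and its image is not contained in $\iota (S)$. Then $F\in \partial _x^{\sim}$.
\end{lemma}
\begin{proof}
For $t\in \cc$ the map $\iota +t\psi$ is injective on the fiber at $x$, so it is injective as a map of sheaves. By properness of the Quot scheme the images extend to a family of subsheaves $S_t\subset E'|_D$, $t\in \pp ^1$, with flat quotients. Let $E_t$ be the preimage of $S_t(D)$ in $E'(D)$. This is a flat family of torsion-free sheaves of determinant $L$, with $E_0=E$. Since $E_t\subset E(D)$ and $E$ is $e$-stable, every $E_t$ is $\mu$-stable.

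Write $\bigwedge ^k(\iota +t\psi )=\sum _{i=0}^{l}t^iv_i$ with $v_l\neq 0$. We have $l\geq 1$, since otherwise all the maps $\iota +t\psi$ would have image in $\iota (S)$. So $v_l$ vanishes to order at least $m$ at $x$. The maps $\det S_t\rightarrow \bigwedge ^kE'|_D$ define a morphism from $\pp ^1$ to the projective space of $\Hom (\det S,\bigwedge ^kE'|_D)$, whose value at $\infty$ is $[v_l]$. Hence $S_{\infty}$ has colength at least $m$ at $x$ in its saturation. Therefore $E_{\infty}$ has colength at least $m$ at $x$ in its double dual.

The family $E_t$ is locally free near $t=0$. So the finite length quotient $E\rightarrow E/F$ extends to a flat family of quotients of $E_t$, first over a Zariski neighborhood of $0$ and then over $\pp ^1$. The kernels give a rational curve in $M$ from $F$ to a point of $\partial _x$.
\end{proof}

\begin{proposition}
\label{threecases}
Let $F\in M$ be $e$-stable and $E=F^{\ast\ast}$. Let $\ell$ be the total length of $E/F$ at the points of $D$. Then $F\in \partial _x^{\sim}$ in each of the following cases:
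\newline
(i)---$\ell \geq g+m$;
\newline
(ii)---$E|_D$ has a quotient line bundle of degree at most $(L.D)/r-g-m$;
\newline
(iii)---the vector bundle $E|_{2D}$ is decomposable.
\end{proposition}
\begin{proof}
Case (i): choose any quotient line bundle $Q$ of $E|_D$. For an effective divisor $P$ of degree $\ell$ on $D$, let $F_P\subset E$ be equal to $F$ away from $D$ and to $\ker (E\rightarrow Q|_P)$ near $D$. By Lemma \ref{punctual}, $F\sim F_P$ for some $P$. Since $\ell -m\geq g$, the divisor $P$ is linearly equivalent to a divisor $P'\geq mx$. The pencil which they span joins $F_P$ to $F_{P'}\in \partial _x$.

Case (ii): let $Q$ be the given quotient. We have $\deg E'|_D=L.D-D^2$, so
$$
\chi (S^{-1}\otimes E'|_D(-mx))=L.D+(r-1)D^2-r(\deg Q+m+g-1)>0.
$$
This gives a nonzero $\psi$ vanishing to order $m$ at $x$. It does not factor through $\iota$, because $\Hom (S,S(-mx))=0$. Apply Lemma \ref{break}.

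Case (iii): let $G$ and $Q$ be the restrictions to $D$ of two nonzero complementary summands of $E|_{2D}$, labelled so that $\mu (Q)\leq \mu (G)$. Form $E'$ using the projection onto $Q$. Because the splitting holds on $2D$, we have
$$
E'|_D=G\oplus Q(-D)=G\oplus \iota (S).
$$
The bundle $S^{\ast}\otimes G(-mx)$ has slope at least $D^2-m$, which exceeds $g-1$ by \eqref{Dlarge}. So it has a nonzero section $\psi$, and Lemma \ref{break} applies.
\end{proof}

Double duals do not behave well in families. We therefore translate these conditions into conditions on the restriction of $F$ itself to a thicker curve. Put
$$
j:=g+m+1,\qquad C:=jD.
$$

\begin{corollary}
\label{thick}
There is an integer $\nu$, independent of $n$ and $x$, with the following property. If $F\in M$ is $e$-stable, and $F|_C$ is either decomposable or not $\nu$-regular, then $F\in \partial _x^{\sim}$.
\end{corollary}
\begin{proof}
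Assume that none of the cases of Proposition \ref{threecases} holds, so in particular $\ell \leq j-2$. We show that $F|_C$ is $\nu$-regular and indecomposable.

The map $F|_D\rightarrow E|_D$ has kernel of finite length and cokernel of length at most $\ell$. If $H^1(F|_D(tH))\neq 0$, Serre duality gives a nonzero map $F|_D\rightarrow K_D(-tH)$. It extends to $E|_D$ if we allow $\ell$ poles, so $E|_D$ has a quotient line bundle of degree at most $2g-2-te+\ell$. Since (ii) fails, this bounds $t$. The sheaf $F|_C$ has a filtration with quotients $F|_D(-iD)$ for $0\leq i<j$, so it is $\nu$-regular for some $\nu$ independent of $F$, $n$ and $x$.

Let $u$ be an idempotent endomorphism of $F|_C$. We work on small affine open sets meeting $D$, with a local equation $y$ for $D$. There $y^{\ell}E\subset F\subset E$. So multiplication by $y^{\ell}$ on $F$ factors through a free module, and $y^{\ell}$ annihilates $\Ext ^1(F,F)$. The obstruction to lifting $u$ to an endomorphism of $F$ lies in this module. Reducing $u$ modulo $y^{j-\ell}$ multiplies the obstruction by $y^{\ell}$, so the reduction does lift.

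A local lift extends uniquely to $E$. Two lifts differ by $y^{j-\ell}$ times an endomorphism, and $j-\ell \geq 2$. So the lifts induce a global endomorphism of $E|_{2D}$. It agrees with $u$ at the generic point of $2D$, hence it is idempotent. Since (iii) fails it is $0$ or $1$. Replacing $u$ by $1-u$ if necessary, we may assume that it is $0$.

The image $I$ of $u$ is then a direct summand of $F|_C$ of finite length. It lies in the kernel $y^jE/y^jF$ of $F|_C\rightarrow E|_C$. This kernel is contained in $y\cdot F|_C$, because $y^{j-1}E\subset F$. As $I$ is a direct summand we get $I=yI$, so $I=0$.
\end{proof}

\section{A Lefschetz theorem for the boundary}
\label{sec-lefschetz}

Keep the notation of \S \ref{sec-curves} and put $\eta :=c_1(\Ll _C)$. Say that an irreducible closed subvariety of $M$ is {\em swept} if it has a dense open subset contained in $\partial _x^{\sim}$.

\begin{theorem}
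\label{lefschetz}
There is an integer $N$ such that for all $n\gg 0$ and all $x\in D$, the class $\eta ^N\cap [M]$ is represented by a cycle supported on a finite union of swept subvarieties.
\end{theorem}
\begin{proof}
Consider the $\nu$-regular sheaves $G$ on $C$ with Hilbert polynomial $\chi _C$, together with a basis of $H^0(G(\nu H))$ up to scalars. They are parametrized by an open subscheme $\Qq$ of a Quot scheme. The group $\Gamma =PGL_{\chi _C(\nu )}$ acts on $\Qq$, with stabilizers ${\rm Aut}(G)/\cc ^{\ast}$. Scalars act trivially on the line \eqref{det}, so that formula defines a $\Gamma$-linearized line bundle $\Ll _{\Qq}$. None of this depends on $n$ or $x$. Put
$$
N:=\dim \Qq +1 .
$$
By (A) and (B) we may assume that $M$ is irreducible and that every subvariety of codimension at most $N$ meets the $e$-stable locus.

Let $Y\subset M$ be an irreducible closed subvariety of codimension at most $N$. If $Y$ is swept, put $\delta (Y):=-1$. Otherwise, by Corollary \ref{thick}, the open set $Y'\subset Y$ where $F$ is $e$-stable and $F|_C$ is $\nu$-regular is nonempty. A flat family of torsion-free sheaves restricts to a flat family on $C$. So the principal $\Gamma$-bundle over $Y'$ of bases of $H^0(F|_C(\nu H))$ up to scalars maps equivariantly to $\Qq$, and $\Ll _{\Qq}$ pulls back to $\Ll _C$. Let $\Qq _Y$ be the closure of the image, an irreducible invariant subvariety, and put $\delta (Y):=\dim \Qq _Y$.

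We claim that if $\delta (Y)\geq 0$ and $Y$ has codimension less than $N$, then $\eta \cap [Y]$ is represented by a combination of divisors $Y_i\subset Y$ with $\delta (Y_i)<\delta (Y)$.

The decomposable sheaves form a constructible subset of $\Qq _Y$. It is not dense, since otherwise $Y$ would be swept by Corollary \ref{thick}. The endomorphism algebra of an indecomposable sheaf is local, so its stabilizer in $\Gamma$ is unipotent and acts trivially on the fiber of $\Ll _{\Qq}$. A dense open substack of the reduced stack $[\Qq _Y/\Gamma ]$ is a gerbe over a variety \cite[Tag 06RC]{Stacks}. After shrinking, the stabilizers act trivially on $\Ll _{\Qq}$, so this line bundle descends to the variety and is generically trivial there. Thus $\Ll _{\Qq}$ has a nowhere vanishing invariant section over a dense invariant open subset $U\subset \Qq _Y$.

This section trivializes $\Ll _C$ over the dense open subset of $Y'$ corresponding to $U$. Let $Y_i$ be a component of its divisor on $Y$. The general point of $Y_i$ is $e$-stable. If $Y_i$ is not swept, then it meets $Y'$ and $\Qq _{Y_i}\subset \Qq _Y-U$. In either case $\delta (Y_i)<\delta (Y)$, which proves the claim.

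Start from $Y=M$, for which $\delta (M)\leq N-1$, and apply the claim repeatedly. After at most $N$ steps only swept subvarieties are left. Further intersections with $\eta$ can be taken inside them.
\end{proof}

\section{Sheaves with a fat singular point}
\label{sec-fat}

We now show that if $m$ is a large enough constant, then the points of $\partial _x$ are governed by their second Chern classes.

\subsection{Choice of $m$}
\label{sec-constants}
Fix $b\geq 1$ such that $e_0:=bH^2>rK_X.H$ and $\Oo _X(bH)$ has no higher cohomology. Note that $e_0>K_X.H$. Let $\gamma$ be the genus of the smooth curves $B\in |bH|$. By the Grauert--M\"ulich theorem \cite[\S 3.1]{HL} there is a constant $\beta$ with the following property: if $E$ is a $\mu$-semistable bundle of rank $r$ and determinant $L$, then for general $B$,
\begin{equation}
\label{GM}
\mbox{the Harder--Narasimhan slopes of }E|_B\mbox{ lie in }[-\beta ,\beta ].
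\end{equation}

Fix an integer $d\geq \beta +2\gamma$. If \eqref{GM} holds and $Q$ is any line bundle of degree $d$ on $B$, then $E^{\ast}|_B\otimes Q$ is globally generated of rank at least two. So there is a surjection $E|_B\rightarrow Q$. For $E'=\ker (E\rightarrow Q)$, the bundle $E'|_B$ is an extension of $\ker (E|_B\rightarrow Q)$ by $Q(-B)$. Its slopes are therefore bounded below by a constant $-\beta '$. Fix $m\geq 1$ such that
$$
s:=d-B^2-m\leq -\beta '-2\gamma .
$$
Then for every line bundle $S$ of degree $s$ on $B$,
\begin{equation}
\label{rho}
h^1(S^{-1}\otimes E'|_B)=0,\qquad h^0(S^{-1}\otimes E'|_B)=\rho +1
\end{equation}
for a constant $\rho \geq 0$.

\subsection{The subvariety $W$}
Let $n\gg 0$. By (A) and (B) we can choose an $e_0$-stable vector bundle in $M(n-m)$, and then a smooth curve $B$ for which \eqref{GM} holds. By openness, these properties hold with the same $B$ for the general point of $M(n-m)$. Let $x$ be any point of $B$.

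Let $J=\Pic ^s(B)$, and let $\Pp$ be a Poincar\'e bundle on $J\times B$, trivial on $J\times \{ x\}$. For $i=0,1$ put
$$
\chi _i:=\chi (S(B+iH))\quad (S\in J),\qquad \delta _i:=c_1(R\pi _{\ast}\Pp (B+iH))\in \Pic (J).
$$
Both $\delta _i$ are algebraically equivalent to minus the theta divisor, and $\chi _1-\chi _0=e_0$. So
$$
\theta :=(\chi _0\delta _1-\chi _1\delta _0)/e_0\in \Pic (J)_{\qq}
$$
is algebraically equivalent to the theta divisor. It is therefore symmetric with respect to a suitable origin $S_0\in J$, and by \cite{BeauvilleFourier},
\begin{equation}
\label{theta}
\theta ^{\gamma}=\gamma !\, [S_0]\quad \mbox{in }\CH _0(J)_{\qq}.
\end{equation}
Put $Q:=S_0(B)(mx)$, a line bundle of degree $d$ on $B$.

Choose a smooth irreducible affine variety $Z$ dominating $M(n-m)$, which carries a family $\Ee$ of $e_0$-stable bundles satisfying \eqref{GM} and a surjection $\Ee |_{Z\times B}\rightarrow Q$. We shall shrink $Z$ freely. Put
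$$
\Ee ':=\ker (\Ee \rightarrow Q),\qquad F_z:=\ker (\Ee _z\rightarrow Q|_{mx}).
$$
The sheaves $F_z$ define a map $\sigma :Z\rightarrow M=M(n)$. Let $W=W(n)$ be the closure of its image.

\begin{lemma}
\label{absorb}
We have $\partial _x\subset W^{\sim}$.
\end{lemma}
\begin{proof}
Given $F\in \partial _x$, choose $F\subset F_1\subset F^{\ast\ast}$ with $F_1/F$ of length $m$ and supported at $x$. Then $F_1$ is a $\mu$-stable point of the irreducible variety $M(n-m)$. So it is the special fiber of a family over a smooth curve whose general fibers come from $Z$. The quotients $Q|_{mx}$ of the general fibers specialize to a quotient of $F_1$ of length $m$ supported at $x$. Its kernel $F'$ lies in $W$, and $F\sim F'$ by Lemma \ref{punctual}.
\end{proof}

\subsection{A projective bundle over the Jacobian}
By \eqref{rho}, the triples consisting of $z\in Z$, $S\in J$ and a nonzero map $S\rightarrow \Ee '_z|_B$ up to scalars form a $\pp ^{\rho}$-bundle $R\rightarrow Z\times J$. Taking the preimage of $S(B)$ in $\Ee '_z(B)$ gives a flat family $\Ff _R$ with an exact sequence
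\begin{equation}
\label{Rseq}
0\rightarrow \Ee '\rightarrow \Ff _R\rightarrow \Pp (B)\otimes \Oo _R(-1)\rightarrow 0 .
\end{equation}
Its members are $\mu$-stable, being contained in $\Ee _z(B)$. The inclusion $S_0\subset Q(-B)\subset \Ee '_z|_B$ gives a section of $R\rightarrow Z$, along which $\Ff _R$ is the family $F_z$. In particular $\Ff _R$ defines a map $R\rightarrow M$.

\begin{lemma}
\label{homs}
Let $z\in Z$ and let $F$ be any semistable sheaf defining a point of $M$. Then $\Ext ^2(\Ee '_z,F)=0$, and every nonzero map $\varphi :\Ee '_z\rightarrow F$ is injective. If the divisor of $\det \varphi \in H^0(\Oo _X(B))$ is $B$, then $(F,\varphi )$ is isomorphic to the pair given by \eqref{Rseq} at a unique point of $R$ over $z$.
\end{lemma}
\begin{proof}
Write $\mu =\mu (F)$, so that $\mu (\Ee '_z)=\mu -e_0/r$. A subsheaf of $\Ee '_z\otimes K_X$ of rank $r$ has slope at most $\mu -e_0/r+K_X.H<\mu$. A nonzero subsheaf of smaller rank has slope less than $\mu -e_0+K_X.H<\mu$. So $\Hom (F,\Ee '_z\otimes K_X)=0$, and the first assertion follows by duality.

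Suppose $\ker \varphi$ has rank $k$ with $0<k<r$. The image has degree at most $(r-k)\mu$, so the kernel has degree at least $k\mu -e_0$. This contradicts $e_0$-stability of $\Ee _z$.

If $\det \varphi$ has divisor $B$, then $\varphi ^{-1}$ has at most a simple pole along $B$, and it embeds $F$ in $\Ee '_z(B)$. The quotient $F/\Ee '_z$ is a subsheaf of rank one of $\Ee '_z(B)|_B$. Its degree is determined by $c_2(F)$, so it is $S(B)$ with $S\in J$.
\end{proof}

In the space of pairs (D), let $T$ be the closure of the part lying over the stable locus, with its reduced structure. It is an irreducible projective variety with a family $\Ff$ of semistable sheaves. The map $f:T\rightarrow M$ is a $\pp ^{\kappa}$-bundle over the stable locus, for some $\kappa$.

\begin{proposition}
\label{graph}
After shrinking $Z$, there is a polynomial $\Xi$ with rational coefficients, in the Chern classes of $R\pi _{\ast}(\Ee '^{\ast}\otimes \Ff )$ and of line bundles on $T$, such that
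$$
(f\times 1)_{\ast}(\Xi \cap [T\times Z])=[{\rm graph}(\sigma )]\quad \mbox{in }\CH _{\ast}(M\times Z)_{\qq}.
$$
\end{proposition}
\begin{proof}
By Lemma \ref{homs}, $R\pi _{\ast}(\Ee '^{\ast}\otimes \Ff )$ is represented by a map of vector bundles $U_0\rightarrow U_1$ on $T\times Z$. Let $\pp$ be the bundle of lines in $U_0$. The zero locus $P_1$ of the induced section of $U_1(1)$ consists of the triples $(t,z,[\varphi ])$ with $0\neq \varphi :\Ee '_z\rightarrow \Ff _t$.

Write $\det \Ff =\Lambda \boxtimes L$, and shrink $Z$ so that $\det \Ee '$ comes from $X$. On $P_1$, the determinant of $\varphi$ is a nowhere vanishing section of $H^0(\Oo _X(B))\otimes \Lambda (r)$. The locus $P_2\subset P_1$ where its divisor is $B$ is therefore the zero locus of a section of $\Lambda (r)^{\oplus \dim |B|}$.

On $T\times _MR$ the families $\Ff$ and $\Ff _R$ differ by a line bundle. So \eqref{Rseq} defines a proper map $T\times _MR\rightarrow P_2$, under which $\Ff (1):=\Ff \otimes \Oo _{\pp}(1)$ pulls back to $\Ff _R$. This map is bijective by Lemma \ref{homs}. Hence $P_2$ is irreducible of dimension $\kappa +\dim Z+\gamma +\rho$.

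This is the expected dimension. Indeed, for a sheaf $F$ of the family $\Ff _R$, duality for the divisor $B$ gives
$$
\chi (\Ee '_z,F)-\chi (F,F)=\chi (B,S^{-1}\otimes F|_B)=\rho +1+B^2 .
$$
We also have $\dim M=\chi (\Oo _X)-\chi (F,F)$ and $\dim |B|=\chi (\Oo _X)+B^2-\gamma$. Therefore
$$
\dim M+\chi (\Ee '_z,F)-1-\dim |B|=\gamma +\rho ,
$$
as required. By \cite[Proposition 14.1]{Fulton},
\begin{equation}
\label{euler}
c_{\rm top}(U_1(1))\, c_1(\Lambda (r))^{\dim |B|}\cap [\pp ]=c\, [P_2]\qquad \mbox{with }c>0.
\end{equation}

It remains to cut $P_2$ down. On $\pp$ put $\lambda _i:=c_1(R\pi _{\ast}(\Ff (1)\otimes \Oo _X(iH)))$ for $i=0,1$. Shrink $Z$ so that the line bundles $\det R\pi _{\ast}\Ee '(iH)$ are trivial. By \eqref{Rseq}, the pullback of $\lambda _i$ to $T\times _MR$ is $\delta _i-\chi _i\zeta$, where $\zeta =c_1(\Oo _R(1))$. Thus on $T\times _MR$,
$$
\chi _0\lambda _1-\chi _1\lambda _0=e_0\theta ,\qquad \lambda _0-\lambda _1=e_0\zeta +\delta _0-\delta _1 .
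$$
Let $\xi$ be an ample class on $T$. Multiply \eqref{euler} by
$$
\xi ^{\kappa}\, (\chi _0\lambda _1-\chi _1\lambda _0)^{\gamma}\, (\lambda _0-\lambda _1)^{\rho}
$$
and push forward to $M\times Z$.

On the right side we may first push forward from $T\times _MR$ to $R$. The first factor gives a positive multiple of $[R]$. By \eqref{theta}, the second cuts this down to the $\pp ^{\rho}$-bundle over $Z\times \{ S_0\}$. After shrinking $Z$, this bundle is trivial and our section of $R\rightarrow Z$ is constant, so the third factor cuts it down to the section. We obtain a positive multiple of the graph of $\sigma$.

On the left side we have $c_{\rm top}(U_1(1))$ times a polynomial in $c_1(\Oo _{\pp}(1))$ and divisor classes from $T$. The pushforward to $T\times Z$ of $c_{\rm top}(U_1(1))\, c_1(\Oo _{\pp}(1))^i$ is a Chern class of $U_1-U_0$. This gives $\Xi$.
\end{proof}

\begin{corollary}
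\label{tame}
(a)---For every $p$ and every $\alpha \in H^{p,0}(M)$ there is $w\in \Aa ^p$ such that $\alpha -\tau (w)$ vanishes on $W$.
\newline
(b)---Two points of $W$ with the same $c_2$ in $\CH _0(X)_{\qq}$ have the same class in $\CH _0(M)_{\qq}$.
\end{corollary}
\begin{proof}
After shrinking $Z$, the map $\sigma$ lifts to $T$. Choose a smooth projective compactification $\overline{Z}$ to which the lift extends. Then $\sigma$ extends to a surjection $\overline{Z}\rightarrow W$, induced by a family $\Gg$ of semistable sheaves. Shrinking again, $\Gg$ restricts to the family $F_z$ over $Z$. The class
$$
\varepsilon :=[\Gg ]-[S_0(B)]\in K(\overline{Z}\times X)
$$
then restricts to $[\Ee ']$. Using $\varepsilon$ in place of $\Ee '$, define
$$
\Phi :=(f\times 1)_{\ast}(\Xi (\varepsilon )\cap [T\times \overline{Z}]).
$$
By Proposition \ref{graph}, $\Phi$ differs from the graph of $\sigma$ by a cycle supported over $\overline{Z}-Z$.

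(a) Let $\tilde{\alpha}\in H^p(M,\cc )$ represent $\alpha$. The difference $\sigma ^{\ast}\tilde{\alpha}-\Phi ^{\ast}\tilde{\alpha}$ is supported on a divisor of $\overline{Z}$, so it has no component of type $(p,0)$. Thus $\sigma ^{\ast}\alpha$ is the $(p,0)$ component of $\Phi ^{\ast}\tilde{\alpha}$. By Grothendieck--Riemann--Roch, $\Xi (\varepsilon )$ is a polynomial with coefficients in $H^{\ast}(T)$ in the K\"unneth factors of $\ch (\Gg )$ lying in $H^{\ast}(\overline{Z})$. Integrating over $T$, we see that $\Phi ^{\ast}\tilde{\alpha}$ is a polynomial with complex coefficients in these factors.

We may take the factors to be of pure Hodge type. Only those of type $(i,0)$ contribute to the $(p,0)$ component. In $\ch _k(\Gg )$, which has type $(k,k)$, such a factor is paired with a class of type $(k-i,k)$ on $X$, so $k\leq 2$. For $i>0$ nothing comes from $k\leq 1$, because the determinant is fixed. The factors coming from $k=2$ are the forms $\sigma ^{\ast}\tau (\omega )$. Hence $\sigma ^{\ast}\alpha =\sigma ^{\ast}\tau (w)$ for some $w\in \Aa ^p$.

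(b) Any zero-cycle on $\overline{Z}$ is rationally equivalent to one supported in $Z$. So $\Phi$ and $\sigma$ induce the same map on $\CH _0(\overline{Z})_{\qq}$, and for every $z\in \overline{Z}$,
$$
[\sigma (z)]=f_{\ast}(\Xi (\varepsilon _z)\cap [T])\quad \mbox{in }\CH _0(M)_{\qq}.
$$
The right side depends only on $\varepsilon _z\in K(X)_{\qq}$, which is determined by $c_2(\Gg _z)\in \CH _0(X)_{\qq}$.
\end{proof}

\section{Hodge numbers and zero-cycles}

We make the choices in the following order. The constant $m$ is that of \S \ref{sec-constants}. For this $m$ we fix the curve $D$ of \S \ref{sec-curves} and the constant $N$ of Theorem \ref{lefschetz}. Let $n_0$ be large enough that all the preceding results hold for $n\geq n_0$. For each such $n$ we choose $B$ as in \S \ref{sec-fat}, take $x\in B\cap D$, and form $W=W(n)$.

Let $V\subset M(n)$ be the union of swept subvarieties given by Theorem \ref{lefschetz}. By Lemma \ref{absorb}, each of them has a dense open subset contained in $W^{\sim}$, so Lemma \ref{chains} applies to it.

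\subsection{The main theorems}

\begin{proposition}
\label{detect}
Suppose $n\geq n_0$ and $p\leq \dim M-N$. A form $\alpha \in H^{p,0}(M)$ which vanishes on $W$ is zero.
\end{proposition}
\begin{proof}
By Lemma \ref{chains}, $\alpha$ vanishes on $V$. Let $\tilde{\alpha}\in H^p(M,\cc )$ represent $\alpha$. It pulls back to zero on a resolution of any subvariety of $V$. Since $\eta ^N\cap [M]$ is supported on $V$ and $\dim M-p\geq N$, we get
$$
\int _{[M]}\tilde{\alpha}\cup \overline{\tilde{\alpha}}\cup \eta ^{\dim M-p}=0 .
$$
Compute this integral on a resolution of $M$. There $\tilde{\alpha}$ is represented by the holomorphic form $\alpha$. By (A) and (C), $\eta$ is represented by a semipositive $(1,1)$-form which is strictly positive on a dense open set. The integrand $i^{p^2}\alpha \wedge \overline{\alpha}\wedge \eta ^{\dim M-p}$ is nonnegative, and it is positive at the points of that open set where $\alpha \neq 0$. So $\alpha =0$.
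\end{proof}

\begin{theorem}
\label{main}
Let $(X,H)$ be a polarized smooth complex projective surface, let $r\geq 2$, and let $L$ be a line bundle. There is a constant $N=N(X,H,r,L)$ such that for every $n$ with $M(n)$ nonempty and every $p\leq \dim M(n)-N$, the map
$$
\tau :\bigoplus _{i+2k=p}{\textstyle \bigwedge ^i}H^0(\Omega ^1_X)\otimes {\rm Sym}^kH^0(K_X)\longrightarrow H^{p,0}(M(n))
$$
is an isomorphism.
\end{theorem}
\begin{proof}
By Bogomolov's inequality, only finitely many $M(n)$ with $n<n_0$ are nonempty. Increase $N$ beyond their dimensions, so that we may assume $n\geq n_0$.

Given $\alpha \in H^{p,0}(M(n))$, Corollary \ref{tame}(a) provides $w$ such that $\alpha -\tau (w)$ vanishes on $W$. By Proposition \ref{detect}, $\alpha =\tau (w)$. This proves surjectivity.

For injectivity, suppose $w\in \Aa ^p$ and $\tau (w)=0$ on $M(n)$. We first show that the relation persists when $c_2$ is increased. The subvariety $W(n+m)$ is dominated by a family of sheaves $F_z\subset \Ee _z$, with $\Ee _z\in M(n)$ and
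$$
c_2(F_z)=c_2(\Ee _z)+m[x]\quad \mbox{in }\CH _0(X).
$$
The two families induce the same forms $\tau (\omega )$ on their parameter space. So the form $\tau (w)$ on $M(n+m)$ vanishes on $W(n+m)$, and it is zero by Proposition \ref{detect}. By induction, $\tau (w)=0$ on $M(n+l)$ for every positive multiple $l$ of $m$.

Take such an $l\geq p$ and a $\mu$-stable bundle $E\in M(n)$. Consider the kernels of the surjections $E\rightarrow \bigoplus _{i=1}^l\cc _{x_i}$ for distinct points $x_i$. The parameter space dominates $X^l$, and on it $\tau (\omega )$ is the pullback of $\sum _i{\rm pr}_i^{\ast}\omega$. So $w$ is killed by the substitution $\omega \mapsto \sum _i{\rm pr}_i^{\ast}\omega$, with values in
$$
H^0(X^l,\Omega ^{\bullet})=\left( \cc \oplus H^0(\Omega ^1_X)\oplus H^0(K_X)\right) ^{\otimes l}.
$$
Suppose $w\neq 0$, and let $k\leq l$ be the largest number of generators occurring in a monomial of $w$. Look at the component of the image which has positive degree in exactly the first $k$ tensor factors. It is the graded symmetrization of the part of $w$ of length $k$, so it is nonzero. This contradiction shows that $w=0$.
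\end{proof}

\begin{theorem}
\label{cycles}
There is a constant $N$ such that for $n\gg 0$, the nonzero class $\eta ^N\cap [M(n)]$ is supported on a closed subset $V\subset M(n)$ with the following property. For any $F,F'\in V$,
$$
c_2(F)=c_2(F')\mbox{ in }\CH _0(X)_{\qq}\quad \Longrightarrow \quad [F]=[F']\mbox{ in }\CH _0(M(n))_{\qq}.
$$
\end{theorem}
\begin{proof}
The class is nonzero by (C), as soon as $\dim M(n)\geq N$. By Lemma \ref{chains}, $V\subset W^{\sim}$. Moving along a rational curve in $M(n)$ changes neither the class of a point in $\CH _0(M(n))_{\qq}$, nor $c_2$ in $\CH _0(X)_{\qq}$. To see the latter, lift the curve to $T$ after a finite cover and use that the fibers of the cover are linearly equivalent. So we may assume $F,F'\in W$ and apply Corollary \ref{tame}(b).
\end{proof}

\subsection{Examples}
If $p_g(X)=q(X)=0$, Theorem \ref{main} says that $h^{p,0}(M(n))=0$ for $0<p\leq \dim M(n)-N$, even when $X$ is of general type.

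If $\omega$ is any nonzero two-form on $X$, it says that $\tau (\omega )^k\neq 0$ for $2k\leq \dim M(n)-N$. So for $n\gg 0$ the Mukai--Tyurin form has generic corank at most $N+1$, whatever the singularities of the divisor of $\omega$. For a smooth canonical curve the corank was studied in \cite[\S 2]{OGradySurvey}.

We end with the moduli spaces of \cite{MS}.

\begin{corollary}
Let $X\subset \pp ^3$ be a smooth quintic surface, with $H=\Oo _X(1)$, $r=2$ and $L=\Oo _X(-1)$. There is a constant $N$ such that for all $n$ and all $0\leq p\leq 4n-20-N$,
$$
h^{p,0}(M(n))=\binom{p/2+3}{3}\quad \mbox{if $p$ is even},\qquad h^{p,0}(M(n))=0\quad \mbox{if $p$ is odd}.
$$
\end{corollary}
\begin{proof}
Here $q=0$ and $p_g=4$, and $\dim M(n)=4n-20$ for $n\gg 0$ (for $n\geq 10$ if $X$ is very general, by \cite{MS}). Apply Theorem \ref{main}, increasing $N$ to exclude the remaining values of $n$.
\end{proof}

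\end{document}
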